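\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newcommand{\E}{{\sf E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Locality of the Contact Process Threshold on Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the contact process on a sequence of sparse expanders $G_n$, with
$n$ vertices, converging locally to a random rooted graph $G$. We prove that
the infection lasts for a time exponential in $n$ whenever the infection
rate exceeds the critical value of $G$, and for a subexponential time below
that value. Under a non-explosion condition we also identify the density of
the long-lived state. The limit need not be a tree, and no symmetry,
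independence or bound on the maximum degree is assumed. The main step is an
inequality, valid on every finite graph, which prevents a surviving
infection from hiding in a small set of exceptional vertices.

We also disprove a conjecture of van den Berg, H\"aggstr\"om and Kahn on
conditional association in partially directed graphs.
\end{abstract}

\section{Introduction and an inequality for arbitrary graphs}

Our subject is the lifetime of the contact process on a large finite graph.
Recall that in this process each infected vertex recovers at rate $1$ and
infects each of its neighbors at rate $\la$. On a finite graph the infection
eventually disappears. The basic question is whether the value of $\la$ at
which it starts to persist for an exponentially long time can be read off
from the local structure of the graph. We show that on expanders it can.

This section states the results and proves the inequality behind them,
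Theorem~\ref{ineq}. Section~2 treats expanders. Section~3, which is
independent of the rest, answers a question from \cite{BHK}.

Something should be said about the method. Earlier proofs for random graphs
use the fact that the infection keeps entering fresh, independent subtrees.
Without this, a surviving infection might retreat into ever rarer parts of
the graph, about which neither local convergence nor expansion says anything.
We rule this out by studying the logarithm of an avoidance probability, the
quantity whose submodularity is established in \cite[Section~3]{BHK}. The
rest of the argument uses sprinkling, in the tradition of \cite{AKS,ABS},
together with a random change of speed.

\bigskip
We use the graphical representation (see \cite{L}). Each vertex carries
recovery marks at rate $1$, and each ordered pair of neighbors carries arrows
at rate $\la$. A path moves forward in time, follows finitely many arrows,
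and avoids the marks. The set reached at time $t$ from $S$ is $\eta^S_t$.
Reversing time gives
\begin{equation}\label{dual}
\Pr(y\in\eta^x_t)=\Pr(x\in\eta^y_t),\qquad
\Pr(x\in\eta^V_t)=\Pr(\eta^x_t\ne\emptyset),
\end{equation}
where $V$ is the vertex set. The law of $\eta^V_t$ is stochastically
decreasing in $t$.

Let $G_n$ be a graph with $n$ vertices, where $n\to\infty$, possibly along a
subsequence. The sequence is {\em sparse} if its average degrees are bounded,
by $d$ say. It {\em converges locally} to a random, connected, locally finite
rooted graph $(G,o)$ if, for each $r$, the $r$-ball around a uniform vertex
of $G_n$ converges in law to the $r$-ball around $o$. We call it a
{\em weak expander sequence} if there is $\kappa>0$ such that, for each
$\alpha>0$ and all large $n$,
\begin{equation}\label{exp}
\mbox{every $S$ with $\alpha n\le|S|\le n/2$ has at least
$\kappa\alpha^{1/6}|S|$ neighbors outside $S$.}
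\end{equation}
Ordinary vertex expanders satisfy \eqref{exp}. Nothing is required of sets of
size $o(n)$.

For the process on $G$, averaging also over $(G,o)$, put
$$
\theta(\la)=\Pr(\eta^o_t\ne\emptyset\ \ \forall t),\qquad
\la_c=\inf\{\la:\theta(\la)>0\}.
$$

For percolation on expanders, locality of the threshold was proved in
\cite{BNP} for transitive limits; see \cite{KLS,AlBoSa} for refinements and
more general limits. Less is known for the contact process. The threshold was
identified for random regular graphs by Lalley and Su \cite{LS} and by
Mourrat and Valesin \cite{MV}. Jahnel, L\"uchtrath and M\"onch \cite{JLM}
developed the local convergence approach to the problem. Combining it with
work of Nam, Nguyen and Sly \cite{NNS}, they identified the threshold for
configuration models. For general connected graphs of bounded degree,
exponential survival is known when $\la$ exceeds the critical value of
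$\mathbb Z$ \cite{MMVY}, which can be much larger than $\la_c$.

\begin{thm}\label{main}
Let $(G_n)$ be a sparse weak expander sequence converging locally to $(G,o)$.
Start the contact process on $G_n$ with all vertices infected, and let $X_n$
be its extinction time.

\smallskip\noindent
{\rm (a)} If $\la>\la_c$, there are $c,\ga>0$ such that, for all large $n$,
$$
\Pr(|\eta^V_t|<\ga n)\le e^{-cn}\qquad\mbox{for every }t\le e^{cn}.
$$
In particular $\Pr(X_n\le e^{cn})\le e^{-cn}$.

\smallskip\noindent
{\rm (b)} If $\theta(\la)=0$, in particular if $\la<\la_c$, then
$\E X_n\le e^{o(n)}$.
\end{thm}

The content is in (a). Part (b) is easy and does not use expansion (compare
\cite{JLM}).

Say that the process on $G$ {\em does not explode} if almost surely it
infects only finitely many vertices in each bounded time interval. This is
automatic when the degrees are bounded.

\begin{thm}\label{density}
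In the setting of Theorem~\ref{main}(a), suppose that the process on $G$ does
not explode and that $\theta$ is continuous at $\la$. If $t_n\to\infty$ and
$t_n\le e^{cn}$, then
$$
|\eta^V_{t_n}|/n\to\theta(\la)\qquad\mbox{in probability.}
$$
\end{thm}

Since $\theta$ is monotone, the continuity assumption excludes at most
countably many $\la$. By \eqref{dual}, the theorem also shows that an
infection started at a uniform vertex of $G_n$ lasts until time $e^{cn}$ with
probability tending to $\theta(\la)$.

We now give the inequality. A {\em visit} of the process to a set $A$ is a
pair $(y,k)$ with $k$ a positive integer and $y\in A\cap\eta_k$. Informally,
the theorem says that for any $A$ the vertices split into two classes. From
the first class the infection is fairly likely to visit $A$ many times.
Within the second, a slightly weaker infection started from $A$ stays small.

\begin{thm}\label{ineq}
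Take any graph on a set $V$ of $n$ vertices, and let $A\subseteq V$, $\la>0$,
$h>0$, $0<a\le1$ and $T\in\mathbb N$. There is a set $H\subseteq V$ with the
following properties.

\smallskip\noindent
{\rm (a)} For $z\in H$ and real $u\ge0$, the process started from $z$ at time
$u$ makes at least $a/(4h)$ visits to $A$ during $(u,u+T+1]$ with probability
at least $a/11$.

\smallskip\noindent
{\rm (b)} The process $\zeta$ on the subgraph induced by $V\sm H$, with
infection rate $\la e^{-a}$ and recovery rate $e^a$, satisfies
$$
\sum_{x\in A\sm H}\ \sum_{k=1}^T\E|\zeta^x_k|\le \frac{an}{h}.
$$
\end{thm}

\begin{proof}
For $r\in[0,T]$ and $S\subseteq V$, let $N_r^S$ be the number of visits to
$A$ during $(r,T]$ made by the process started from $S$ at time $r$. Put
$$
f_r(S)=-\log\E\, e^{-hN^S_r},\qquad
H=\{z: f_r(\{z\})>a\mbox{ for some }r\in[0,T]\}.
$$

Suppose $f_r(\{z\})>a$, and write $Y=hN^{\{z\}}_r$. Then
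$$
a/2\le1-e^{-a}\le\E(1-e^{-Y})\le a/4+\Pr(Y\ge a/4).
$$
With probability at least $e^{-1}$, the vertex $z$ stays infected from time
$u$ until the first time $u'\ge u$ with $u'-r\in\mathbb Z$. Restarting at
$u'$ gives (a), since $4e<11$.

For (b), note that $N_r^{S\cup\{y\}}\le N_r^S+N_r^{\{y\}}$, and that these
variables are increasing in the arrows and decreasing in the marks. Harris'
inequality therefore gives
\begin{equation}\label{sub}
0\le f_r(S\cup\{y\})-f_r(S)\le f_r(\{y\}).
\end{equation}
Write $d_x=f_r(S)-f_r(S\sm\{x\})$ and $b_y=f_r(S\cup\{y\})-f_r(S)$. Between
integer times, the backward equation for $e^{-f_r}$ reads
$$
\partial_rf_r(S)=\sum_{x\in S}(e^{d_x}-1)
-\la\sum_{x\in S}\ \sum_{y\sim x,\,y\notin S}(1-e^{-b_y}).
$$
Suppose $S\cap H=\emptyset$. By \eqref{sub}, $d_x\in[0,a]$ for $x\in S$ and
$b_y\in[0,a]$ for $y\notin H$. Hence $e^{d_x}-1\le e^ad_x$, and
$1-e^{-b_y}\ge e^{-a}b_y$ for $y\notin H$. Dropping the terms with $y\in H$,
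we get
$$
\partial_rf_r(S)-e^a\sum_{x\in S}d_x
+\la e^{-a}\sum_{x\in S}\ \sum_{y\sim x,\,y\notin S\cup H}b_y\ \le\ 0 .
$$
The left side is the drift of $f_r(\zeta_r)$. At an integer time $k$ we have
$f_{k-}(S)=f_k(S)+h|S\cap A|$. It follows that
$$
f_r(\zeta_r)+h\sum_{1\le k\le r}|\zeta_k\cap A|
$$
is a supermartingale. So for each $z\notin H$,
$$
h\sum_{k=1}^T\ \sum_{x\in A\sm H}\Pr(x\in\zeta^z_k)\le f_0(\{z\})\le a .
$$
Sum over $z$ and use $\Pr(x\in\zeta^z_k)=\Pr(z\in\zeta^x_k)$.
\end{proof}

\noindent{\bf Remarks}

1. The supermartingale estimate is a relative of the ghost field inequalities
of Aizenman and Barsky \cite{AB}; see \cite{AJ} for the contact process.
Swart \cite{S} uses a similar change of function, in the opposite direction,
to prove sharpness on groups. Those arguments concern homogeneous graphs.
Here we remove the set $H$ on which the estimate fails, and use that set to
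send the infection back to $A$.

2. The process $\zeta$ is a contact process with parameter $\la e^{-2a}$, run
at speed $e^a$. The same process on the whole graph can be coupled inside the
process with parameter $\la$, by deleting arrows and adding marks.

3. Theorem~\ref{main} leaves two cases open. It does not decide what happens
at $\la_c$ if $\theta(\la_c)>0$. It also does not cover sequences without
expansion, such as large boxes in a percolation cluster on $\mathbb Z^d$.

\section{Expanders}

Throughout this section $(G_n)$ is as in Theorem~\ref{main}. We write
$G_n(\Delta)$ for the graph on the same vertex set obtained by deleting all
edges at vertices of degree greater than $\Delta$.

\subsection{Preliminaries and a sprinkling lemma}

\begin{lem}\label{local}
Let $\eps>0$.

\smallskip\noindent
{\rm (i)} For each $T$, if $\Delta$ and then $n$ are large enough, the
process on $G_n(\Delta)$ started at a uniform vertex survives to time $T$
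with probability at least $\theta(\la)-\eps$.

\smallskip\noindent
{\rm (ii)} If $t_n\to\infty$, then on $G_n$ we have
$\Pr(|\eta^V_{t_n}|>(\theta(\la)+\eps)n)\to0$.
\end{lem}

\begin{proof}
Survival to time $T$ on $G$ is witnessed by a path inside some finite ball.
This gives (i).

For (ii), we first note that on $G$ survival is almost surely the same as
infecting infinitely many vertices. If finitely many are infected, the
process dies. If infinitely many are, the recovery times following their
first infections contain an infinite sequence of independent exponential
variables. This sequence is unbounded, so the process survives.

We can therefore choose $r$ and $T$ so that, with probability less than
$\theta(\la)+\eps/2$, the process from $o$ leaves the $r$-ball or survives to
time $T$. In $G_n$, let $Y_x$ be the indicator of the same event for the
process run backwards from $(x,t_n)$. When $t_n\ge T$, $x\in\eta^V_{t_n}$
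implies $Y_x=1$. The variables $Y_x,Y_y$ are independent if $x,y$ are at
distance more than $2r+2$. By local convergence this holds for all but
$o(n^2)$ pairs, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Fix $\delta\in(0,1)$. By Lemma~\ref{local}(ii) there is $T$ such that, for
large $n$ and any initial set, $\Pr(|\eta_T|\le\delta n)\ge1/2$. An infected
vertex $x$ recovers within unit time, and before sending any arrow, with
probability at least $1/(2+2\la\deg x)$. By Jensen's inequality, all vertices
of a set of size at most $\delta n$ do so with probability at least
$(2+2\la d/\delta)^{-\delta n}$. Hence
$\E X_n\le2(T+1)(2+2\la d/\delta)^{\delta n}$. Let $n\to\infty$ and then
$\delta\to0$.
\end{proof}

\begin{lem}\label{conc}
Given $\la,\Delta,L,\eps$, there is $c>0$ such that the following holds on
every $n$-vertex graph of maximum degree at most $\Delta$. For any $S$ and
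$u\le t\le2L$,
$$
\Pr\big(\E[\,|\eta^S_t|\mid\eta^S_u]\le\E|\eta^S_t|-\eps n\big)\le e^{-cn}.
$$
Moreover, $t\mapsto\E|\eta^S_t|/n$ is $(1+\la\Delta)$-Lipschitz.
\end{lem}

\begin{proof}
Marks and arrows occur at total rate at most $(1+\la\Delta)n$, which gives
the last statement. Since $\eta^{S\cup\{x\}}=\eta^S\cup\eta^x$, each of them
changes the martingale $u\mapsto\E[\,|\eta^S_t|\mid\eta^S_u]$ by at most
$\max_{x,\,s\le t}\E|\eta^x_s|\le e^{2\la\Delta L}$. The martingale thus has
bounded jumps and predictable quadratic variation $O(n)$. Apply the
Bernstein--Freedman inequality.
\end{proof}

For $\ga>0$ put
$$
D=\ga^{-2},\qquad R=\lfloor\ga^{-1/5}\rfloor,\qquad \tau=D^{-R-1}.
$$
Call a vertex {\em $\ga$-near} a set if it is within distance $R$ of that set
in $G_n(D)$. Balls of radius $R$ in $G_n(D)$ have at most $1/\tau$ vertices.

\begin{lem}\label{near}
If $\ga$ is small enough and $n$ is large, then for every $S$ with
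$|S|\ge\ga n$, all but at most $\ga n$ vertices are $\ga$-near $S$.
\end{lem}

\begin{proof}
At most $d\ga^2n$ vertices have degree greater than $D$. Call the others low.
By \eqref{exp}, a set $U$ of low vertices with $\ga n/2\le|U|\le n/2$ has at
least
$$
\kappa(\ga/2)^{1/6}|U|-d\ga^2n\ge\kappa\ga^{1/6}|U|/2
$$
low neighbors outside $U$. Its neighborhood in $G_n(D)$ therefore exceeds
$n/2$ after $O(\ga^{-1/6}\log(1/\ga))$ steps. So any two sets of at least
$\ga n/2$ low vertices are within distance $R$ in $G_n(D)$. In particular,
fewer than $\ga n/2$ low vertices fail to be $\ga$-near $S$.
\end{proof}

The next lemma says that a backward process which often passes near the
infection is likely to meet it. Fix $\la_1<\la$, and fix $\rho_0\in[1/2,1)$
and $\eps_0\in(0,1]$ with $\la_1/\rho_0\le\la-\eps_0$.

Let $\eta$ be the process with parameter $\la$, from any initial set, on a
graph $\Gamma$ with $G_n(D)\subseteq\Gamma\subseteq G_n$. Given $t$ and
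$\eps\in(0,1)$, call $(y,u)$ {\em supplied} if $0\le u\le t-\tau$ and
$$
\Pr(y\mbox{ is not $\ga$-near }\eta_{t-u-\tau})\le\eps .
$$
This is a deterministic property. Let $\xi^x$ be a contact process on
$\Gamma$ with parameter $\la_1$, started from $x$.

\begin{lem}\label{spr}
There is $C=C(\eps_0)$ such that, for small $\ga$ and with
$K=D^{CR^2}\log(2/\eps)$, the following holds. For each $\rho\in[\rho_0,1]$
and each $x$, the processes can be coupled so that, with probability at least
$1-9\eps$, either $x\in\eta_t$ or there are fewer than $K$ pairs $(y,k)$ with
$k\in\mathbb N$, $y\in\xi^x_k$ and $(y,\rho k)$ supplied. The coupling does
not depend on $\ga$ or $\eps$.
\end{lem}

\begin{proof}
Split the arrows of $\eta$ independently into {\em ordinary} arrows, of rate
$\la_1/\rho$, and {\em reserved} arrows, of rate at least $\eps_0$. Add extra
recovery marks at rate $1/\rho-1$. Let $\xi^x_u$ be the set of $y$ for which
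some path from $(y,t-\rho u)$ to $(x,t)$ uses only ordinary arrows and avoids
all marks. By time reversal this is a contact process with parameter $\la_1$.
Also, $x\in\eta_t$ as soon as $\xi^x_k$ meets $\eta_{t-\rho k}$.

Put $p=(\eps_0\tau/2R)^R$ and $m=\lceil40p^{-1}\log(2/\eps)\rceil$. All balls
in this proof are $R$-balls of $G_n(D)$. For $k=1,2,\ldots$ in turn, consider
the vertices $y\in\xi^x_k$ with $(y,\rho k)$ supplied, and select a maximal
subset of them whose balls are disjoint. Stop once $m$ pairs $(y,k)$ have
been selected. This happens if there are at least $mD^{2R+1}$ candidates, and
$mD^{2R+1}\le K$ for a suitable $C$.

The selection at stage $k$ depends only on the graphical representation after
time $t-\rho k$. Attach to a selected pair the box formed by the ball of $y$
and the time interval $[t-\rho k-\tau,\,t-\rho k]$. These boxes are disjoint.

Call a selected pair {\em clean} if its box contains no recovery mark of
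$\eta$. Given the previous history of the selection, each pair is clean with
probability at least $1/e$. By Hoeffding's inequality, the probability that
$m$ pairs are selected and fewer than $m/4$ are clean is at most
$e^{-m/40}\le\eps/2$.

Call a selected pair {\em close} if $y$ is $\ga$-near
$\eta_{t-\rho k-\tau}$. This set is independent of the selection at stage
$k$. So the expected number of selected pairs that are not close is at most
$\eps m$, and there are $m/8$ or more of them with probability at most
$8\eps$.

Now condition on everything except the reserved arrows, and reveal these in
increasing order of time. When a box is reached, we know whether its pair is
clean and close. If it is, there is a path of length at most $R$ from an
infected vertex to $y$ inside the ball. With conditional probability at least
$p$, reserved arrows traverse this path in order within the box, and then
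$x\in\eta_t$. The probability that at least $m/8$ pairs are clean and close,
and that all these attempts fail, is at most $(1-p)^{m/8}\le\eps/2$. The
three errors add up to $9\eps$.
\end{proof}

\subsection{Exponential survival}

We now prove Theorem~\ref{main}(a). Choose $\la_0<\la_1<\la$ with
$\theta:=\theta(\la_0)>0$ and $a:=\frac12\log(\la_1/\la_0)\le\frac12$. Choose
$\rho_0,\eps_0$ as above. For a large integer $J$ put
$$
T=2^{J-2},\qquad L=2^J+1,\qquad K_0=\frac{a\sqrt T}{4J},
$$
$$
\beta=\frac{a\theta}{50J},\qquad\delta=\frac{\theta}{4J},\qquad
\eps=\frac{\beta}{36},\qquad\ga=\frac{\eps\delta(1-\rho_0)}{16}.
$$
Then $\ga$ is of order $J^{-2}$. The number $K$ of Lemma~\ref{spr} thus has
$\log K=O(J^{4/5}\log J)$, while $\log K_0$ is of order $J$. Fix $J$ so large
that Lemmas~\ref{near} and~\ref{spr} apply and
$$
K_0\ge2K,\qquad T^{-1/2}\le\theta/4,\qquad 3\ga\le\beta/4 .
$$

By Lemma~\ref{local}(i), fix $\Delta\ge D$ such that, for large $n$, the
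process with parameter $\la_0$ on $G_n(\Delta)$, started at a uniform vertex,
survives to time $L$ with probability at least $3\theta/4$. For the rest of
this subsection all processes live on $G_n(\Delta)$. This suffices, since the
process on $G_n$ is larger. Let $\xi$ have parameter $\la_1$ and start at a
uniform vertex, and put $I_j=[2^j,2^{j+1})$.

\begin{claim}\label{scale}
For each large $n$ there is $j\in\{0,\ldots,J-1\}$ with the following
property. For every set $F$ with $|F|\le\delta n$, the process $\xi$ makes at
least $K_0$ visits to $V\sm F$ at times in $I_j$ with probability at least
$\beta$.
\end{claim}

\begin{proof}
Otherwise choose a counterexample $F_j$ for each $j$, and put
$A=V\sm\bigcup_jF_j$. Then $|V\sm A|\le\theta n/4$. Apply Theorem~\ref{ineq}
with parameter $\la_1$ and $h=T^{-1/2}$.

Let $\xi'\subseteq\xi$ have infection rate $\la_1e^{-a}$, recovery rate
$e^a$, and the same starting vertex. It is the process with parameter $\la_0$
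run at speed $e^a\le2$, so it survives to time $T$ with probability at least
$3\theta/4$. If it does so without meeting $H$, then
$\sum_{k=1}^T|\zeta_k|\ge T$. By Theorem~\ref{ineq}(b), the probability that
this happens with the starting vertex in $A$ is at most $a/(hT)\le\theta/4$.
Hence $\xi$ meets $H$ by time $T$ with probability at least $\theta/4$.

By Theorem~\ref{ineq}(a) and the strong Markov property, $\xi$ makes at least
$a\sqrt T/4=JK_0$ visits to $A$ by time $2T+1<2^J$ with probability at least
$a\theta/44$. On that event some $I_j$ contains at least $K_0$ of these
visits. But by the choice of the $F_j$, the probability of this is less than
$J\beta=a\theta/50$.
\end{proof}

For the process with parameter $\la$, write $m_t(S)=\E|\eta^S_t|/n$.

\begin{claim}\label{step}
Let $n$ be large and $t\in[L,2L]$. If $m_s(S)\ge2\ga$ for all
$s\in[t-L,t-\tau]$, then $m_t(S)\ge3\ga$.
\end{claim}

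\begin{proof}
For $s$ in this range, Lemma~\ref{conc} gives
$\Pr(|\eta^S_s|<\ga n)\le\ga$. By Lemma~\ref{near}, the expected number of
vertices that are not $\ga$-near $\eta^S_s$ is at most $2\ga n$. So for each
$u\in[0,2^J]$ there are at most $2\ga n/\eps$ vertices $y$ for which $(y,u)$
is not supplied.

This exceptional set varies with $u$, whereas Claim~\ref{scale} allows only a
fixed one. We deal with this by randomizing the speed. Take $j$ from
Claim~\ref{scale}, and let $\ell(y)$ be the Lebesgue measure of the set of
$u\in[0,2^{j+1}]$ for which $(y,u)$ is not supplied. Put
$$
F=\{y:\ell(y)>(1-\rho_0)2^j/4\}.
$$
Since $\sum_y\ell(y)\le2^{j+2}\ga n/\eps$, we have
$|F|\le16\ga n/(\eps(1-\rho_0))=\delta n$.

Let $\rho$ be uniform on $[\rho_0,1]$ and independent of $\xi$. For
$k\in I_j$, the variable $\rho k$ lies in $[0,2^{j+1}]$ and has density at
most $1/((1-\rho_0)2^j)$. So for $y\notin F$, the pair $(y,\rho k)$ is
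supplied with probability at least $3/4$. By Markov's inequality, given
$\xi$, with probability at least $1/2$ at least half of its visits $(y,k)$ to
$V\sm F$ during $I_j$ have $(y,\rho k)$ supplied.

Claim~\ref{scale} now shows that, for some fixed $\rho\in[\rho_0,1]$, there
are at least $K_0/2\ge K$ such visits with probability at least $\beta/2$.
Apply Lemma~\ref{spr} with this $\rho$ and average over the starting vertex.
This gives
$$
m_t(S)\ge\beta/2-9\eps=\beta/4\ge3\ga .\qedhere
$$
\end{proof}

Call $S$ {\em good} if $m_s(S)\ge2\ga$ for all $s\in[0,L]$. The set $V$ is
good, by \eqref{dual} and the choice of $\Delta$. If $S$ is good, then
Claim~\ref{step}, applied on successive time intervals of length $\tau$,
gives $m_t(S)\ge3\ga$ for all $t\in[L,2L]$.

For $s\in[0,L]$, the random variable $m_s(\eta^S_L)$ has mean
$m_{L+s}(S)\ge3\ga$. By Lemma~\ref{conc}, it is at least $5\ga/2$ except with
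exponentially small probability. Apply this to a finite set of values of $s$
with mesh $\ga/(2+2\la\Delta)$, and use the Lipschitz bound. We obtain
$c_1>0$ such that, for large $n$,
$$
\Pr(\eta^S_L\mbox{ is not good})\le e^{-c_1n}\qquad\mbox{for every good }S .
$$
Consequently $\eta^V_{kL}$ is good for all $k\le e^{c_1n/2}$, except with
probability at most $e^{-c_1n/2}$. One more application of Lemma~\ref{conc},
from the last multiple of $L$ before $t$, proves Theorem~\ref{main}(a).\qed

\subsection{The density of the long-lived state}

We prove Theorem~\ref{density}. All processes now live on $G_n$. Let $c,\ga$
be given by Theorem~\ref{main}(a), and put $t=e^{cn}$. It is enough to show
that for every $\la_0<\la$,
\begin{equation}\label{lower}
\liminf_n\E|\eta^V_t|/n\ge\theta(\la_0).
\end{equation}
Indeed, $\E|\eta^V_s|$ decreases in $s$ and $\theta$ is continuous at $\la$,
so \eqref{lower} gives $\liminf\E|\eta^V_{t_n}|/n\ge\theta(\la)$. Together
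with Lemma~\ref{local}(ii), this implies convergence in probability.

Choose $\la_1\in(\la_0,\la)$ with $a:=\frac12\log(\la_1/\la_0)\le1$. Let
$\xi'\subseteq\xi$ be as in the proof of Claim~\ref{scale}, started at a
uniform vertex $x$. Fix $\sigma>0$, and choose $q\in\mathbb N$ with
$(1-a/11)^q\le\sigma$. We shall give $\xi$ a sequence of $q$ chances to meet
the infection.

Put $s_0=0$. Given the integer $s_i$, where $0\le i<q$, make the following
choices. The constants do not depend on $n$, and the statements hold for
large $n$.

\smallskip
(i) By non-explosion and local convergence, choose $r_i$ and $M_i$ such that,
except with probability $\sigma/q$, the process $\xi'$ stays in the
$r_i$-ball of $x$ until time $s_i$, and the $2r_i$-ball of $x$ has at most
$M_i$ vertices.

(ii) Choose $\ga_i\le\ga$ small enough for Lemmas~\ref{near} and~\ref{spr},
and such that $\eps_i:=\sqrt{2\ga_i}$ satisfies $(M_i+9)\eps_i\le\sigma/q$.
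Put
$$
A_i=\{y:\Pr(y\mbox{ is not $\ga_i$-near }\eta^V_t)\le\eps_i\}.
$$
Theorem~\ref{main}(a) and Lemma~\ref{near} give $|V\sm A_i|\le\eps_in$. Since
the law of $\eta^V_s$ decreases in $s$, every $(y,u)$ with $y\in A_i$ and
$u\le t-1$ is supplied, for the parameters $\ga_i,\eps_i$. Let $K_i$ be the
corresponding number in Lemma~\ref{spr}.

(iii) Put $h_i=a/(4K_i)$, and choose an integer $T_i$ with
$M_ia/(h_iT_i)\le\sigma/q$. Let $H_i$ be the set given by Theorem~\ref{ineq}
for $A_i,\la_1,h_i,a,T_i$. Put $s_{i+1}=s_i+2T_i+1$.

\smallskip
Suppose that $\xi'$ survives to time $s_i+T_i$ and avoids $H_i$ during
$[s_i,s_i+T_i]$. Then some $z\in\xi'_{s_i}$ starts a path of duration $T_i$
outside $H_i$. Outside the exceptional event in (i), $z$ lies in the
$r_i$-ball of $x$. A given $z$ lies in the $r_i$-ball of at most $M_i$
vertices $x$ that satisfy the size bound in (i). So by Theorem~\ref{ineq}(b)
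the probability in question is at most
$$
\frac\sigma q+\frac{M_i}n\Big(|V\sm A_i|
+\sum_{z\in A_i\sm H_i}\Pr(\zeta^z_{T_i}\ne\emptyset)\Big)
\le\frac\sigma q+M_i\eps_i+\frac{M_ia}{h_iT_i}\le\frac{3\sigma}q .
$$
By Lemma~\ref{local}(i), $\xi'$ survives to time $s_q$ with probability at
least $\theta(\la_0)-\sigma$. Hence, with probability at least
$\theta(\la_0)-4\sigma$, it meets $H_i$ during $[s_i,s_i+T_i]$ for every
$i<q$.

At the first such meeting with $H_i$, Theorem~\ref{ineq}(a) gives conditional
probability at least $a/11$ that $\xi$ makes $K_i$ visits to $A_i$ by time
$s_{i+1}$. The probability that all $q$ chances occur and all fail is
therefore at most $(1-a/11)^q\le\sigma$. So with probability at least
$\theta(\la_0)-5\sigma$ there is an $i$ for which $\xi$ makes $K_i$ visits to
$A_i$ by time $s_q$.

Finally, apply Lemma~\ref{spr} with $\rho=1$ for each $i$, using the same
coupling each time. Since $s_q\le t-1$ for large $n$,
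$$
\E|\eta^V_t|/n\ge\theta(\la_0)-5\sigma-\sum_{i<q}9\eps_i
\ge\theta(\la_0)-6\sigma .
$$
This proves \eqref{lower}.\qed

\section{Partially directed percolation}

Consider independent percolation on a graph in which some edges are directed.
Let $C_s$ be the set of edges on open paths starting at $s$, and let $V(C_s)$
be the set of their endpoints. Put
$$
Q=\{V(C_s)\cap V(C_t)=\emptyset\}.
$$
It is proved in \cite[Section~3]{BHK} that if every edge is directed, then,
given $Q$, any two bounded functions that increase in $C_s$ and decrease in
$C_t$ are positively correlated. The authors conjecture that this remains
true when undirected edges are allowed.

\begin{thm}
The conjecture fails for a graph with six vertices and one undirected edge.
\end{thm}

\begin{proof}
Take vertices $s,s',x,y,t,t'$. The directed edges $(s,s')$, $(x,s')$,
$(t,t')$ and $(y,t')$ are open with probability $1$. The directed edges
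$(s,x)$ and $(t,y)$, and the undirected edge $\{x,y\}$, are open with
probability $1/2$.

The event $Q$ fails exactly when $\{x,y\}$ is open together with at least one
of $(s,x)$ and $(t,y)$. So $Q$ consists of five equally likely
configurations. For $A=\{(s,x)\in C_s\}$ and $B=\{(t,y)\in C_t\}$ we find
$$
\Pr(A\cap B\mid Q)=\frac15>\frac4{25}=\Pr(A\mid Q)\Pr(B\mid Q).
$$
Thus ${\bf 1}_A$ and $-{\bf 1}_B$ are strictly negatively correlated given
$Q$.
\end{proof}

\noindent{\bf Remark.} The two clusters attract each other because a single
closed edge keeps both of them apart. By continuity, the example persists
when the probabilities $1$ are replaced by numbers close to $1$.

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D.~J. Barsky, Sharpness of the phase transition
in percolation models, {\em Comm. Math. Phys.} {\bf 108} (1987), 489--526.

\bibitem{AJ} M. Aizenman and P. Jung, On the critical behavior at the lower
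phase transition of the contact process, {\em ALEA} {\bf 3} (2007), 301--320.

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, Largest random
component of a $k$-cube, {\em Combinatorica} {\bf 2} (1982).

\bibitem{AlBoSa} Y. Alimohammadi, C. Borgs and A. Saberi, Locality of random
digraphs on expanders, {\em Ann. Probab.} {\bf 51} (2023).

\bibitem{ABS} N. Alon, I. Benjamini and A. Stacey, Percolation on finite
graphs and isoperimetric inequalities, {\em Ann. Probab.} {\bf 32} (2004).

\bibitem{BNP} I. Benjamini, A. Nachmias and Y. Peres, Is the critical
percolation probability local?, {\em Probab. Theory Related Fields}
{\bf 149} (2011).

\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn, Some conditional
correlation inequalities for percolation and related processes,
{\em Random Structures Algorithms} {\bf 29} (2006).

\bibitem{JLM} B. Jahnel, L. L\"uchtrath and C. M\"onch, Phase transitions for
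contact processes on sparse random graphs via metastability and local limits,
arXiv:2505.22471.

\bibitem{KLS} M. Krivelevich, E. Lubetzky and B. Sudakov, Asymptotics in
percolation on high-girth expanders, {\em Random Structures Algorithms}
{\bf 56} (2020).

\bibitem{LS} S. Lalley and W. Su, Contact processes on random regular graphs,
{\em Ann. Appl. Probab.} {\bf 27} (2017).

\bibitem{L} T.~M. Liggett, {\em Stochastic Interacting Systems: Contact,
Voter and Exclusion Processes}, Springer, 1999.

\bibitem{MMVY} T. Mountford, J.-C. Mourrat, D. Valesin and Q. Yao,
Exponential extinction time of the contact process on finite graphs,
{\em Stochastic Process. Appl.} {\bf 126} (2016).

\bibitem{MV} J.-C. Mourrat and D. Valesin, Phase transition of the contact
process on random regular graphs, {\em Electron. J. Probab.} {\bf 21} (2016).

\bibitem{NNS} D. Nam, O. Nguyen and A. Sly, Critical value asymptotics for
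the contact process on random graphs, {\em Trans. Amer. Math. Soc.}
{\bf 375} (2022).

\bibitem{S} J.~M. Swart, A simple proof of exponential decay of subcritical
contact processes, {\em Probab. Theory Related Fields} {\bf 170} (2018).

\end{thebibliography}

\end{document}
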